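\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\bB}{\mathbb B}
\newcommand{\fe}{\mathfrak e}
\newcommand{\te}{\tilde{\mathfrak e}}
\newcommand{\dG}{d\Gamma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vs}{\varsigma}

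\begin{document}

\title{Derivation of the Townes Soliton as the Ground State\\ of the Two Dimensional Attractive Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ bosons in the plane with an attractive interaction of zero range and no trap.
We prove that their binding energy $B_N$ satisfies
$\log(B_N/B_2)=8\pi N/a^*+c_*+O(N^{-c})$.
Here $a^*$ is the critical coupling of the focusing cubic nonlinear Schr\"odinger equation, and $c_*$ is determined by a renormalized Bogoliubov energy.
In particular $B_{N+1}/B_N\to e^{8\pi/a^*}\approx 8.567$, as predicted by Hammer and Son in 2004.
We also prove that states of almost minimal energy are completely condensed, up to translations and uniformly in time, in the soliton of that equation.
The equation leaves the width of the soliton undetermined. The $N$-body problem selects the width $(a^*/(8\pi B_N))^{1/2}$.
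\end{abstract}

\tableofcontents

\section{Introduction}

In two dimensions, compressing a Bose gas multiplies its kinetic energy and its mean-field interaction energy by the same factor. For one value of the attraction the two balance, and the gas can form a self-bound cloud, the Townes soliton. Such clouds have been prepared in the laboratory \cite{BH,CHu}. Mean-field theory assigns them neither a size nor a binding energy. We determine both from the $N$-body problem.

Jeblick and Pickl \cite{JP} derived the focusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_t\varphi=-\Delta\varphi+a|\varphi|^2\varphi,\qquad a=\int_{\R^2}W<0,
\end{equation}
possibly with an external potential, from the dynamics of $N$ bosons with pair interaction $N^{-1+2\beta}W(N^\beta x)$. Their proof assumes stability of the second kind. They ask how this assumption is related to the strength of the attraction, and they leave open whether it can hold for very short ranges. The relevant strength is the optimal constant $a^*\approx11.70$ in the Gagliardo--Nirenberg inequality
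\begin{equation}\label{GN}
\frac{a^*}2\|\psi\|_4^4\le\|\nabla\psi\|^2\|\psi\|^2 .
\end{equation}
Its normalized optimizers are, up to a phase, the functions $Q_{\lambda,y}=\lambda^{-1}Q((\cdot-y)/\lambda)$, where $Q$ is positive and radial and
\[
-\Delta Q+Q=a^*Q^3,\qquad \|Q\|=\|\nabla Q\|=1,\qquad \|Q\|_4^4=2/a^* .
\]
At $a=-a^*$ they are the solitons of \eqref{nls}. All of them have energy zero. So the equation does not tell us which of them, if any, describes the bound state of $N$ particles.

This question takes a universal form when the range of the interaction is sent to zero at fixed two-body binding energy $B_2$. The limiting Hamiltonian $H_N$, defined in Section~\ref{sec:main}, has no parameter other than $B_2$. With $B_N=-\inf\sigma(H_N)$, the ratios $B_N/B_2$ are therefore pure numbers. In a cloud of size $\lambda$, two particles interact with an effective coupling of about $-8\pi/\log(1/(\lambda^2B_2))$. Hammer and Son \cite{HS} argued that the cloud adjusts its size until $N$ times this coupling equals $-a^*$. They predicted that the ground state is a Townes soliton, and that
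\begin{equation}\label{HSconj}
\frac{B_{N+1}}{B_N}\to e^{8\pi/a^*}\approx8.567,\qquad
\frac{\lambda_{N+1}}{\lambda_N}\to e^{-4\pi/a^*}\approx0.3417
\end{equation}
for its energy and its size $\lambda_N$. Exponential growth of $B_N$ had been predicted earlier by Rajeev \cite{Raj}. Bazak and Petrov \cite{BP} tested the prediction numerically, and Petrov \cite{Pet} computed the constant term of $\log(B_N/B_2)$ by formal Bogoliubov theory. We prove \eqref{HSconj}, the existence of the constant term, and the condensation in the soliton.

There are two difficulties. First, $B_N$ is only of order $\lambda_N^{-2}$, while a soliton of width $\lambda_N$ has kinetic energy $N\lambda_N^{-2}$. The energy must therefore be computed with relative precision $o(1/N)$. Second, the interaction acts on all length scales, and no width is singled out at leading order.

Our strategy is to start from the Birman--Schwinger operator of $H_N$. Its off-diagonal terms do not couple to momenta much larger than those already present. As a result, a restriction of this operator to bounded momenta is \emph{exactly} a Hamiltonian with a cutoff in the total kinetic energy and a renormalized coupling. We show that a group of slow particles cannot contribute to the binding. This allows us to place the cutoff at a power of $N$ times the scale of the cloud. We then localize the center and the width of the cloud and expand around the soliton. Since $B_N$ does not depend on the cutoff, comparing different cutoffs shows that the constant term converges.

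The Hamiltonian $H_N$ was constructed in \cite{DFT,DR}. It is the norm resolvent limit of Hamiltonians with short range potentials \cite{GH,GQT}, and its semigroup gives the moments of the critical stochastic heat flow \cite{GQT}. The estimates in these works give $\log(B_N/B_2)\le CN^2$. Ganguly and Nam \cite{GaNa} proved a doubly exponential lower bound on the moments, in agreement with Rajeev's prediction. For potentials of positive range and subcritical attraction, stability of the second kind was proved in \cite{LNR,NR}, and for ranges close to exponential in \cite{JV}. The dynamics was treated in \cite{CH,JP,NN,BDN,Rei}. The energy results among these concern the leading order, which vanishes in our problem. We know of no earlier proof of \eqref{HSconj}.

Several of our tools are borrowed. Lemma~\ref{lem:GN} is a version of an argument of L\'evy-Leblond \cite{LL} and Lewin \cite{Lew}. Lemma~\ref{lem:tail} is an estimate of Agmon type. The excitation map and the localization in the number of excitations are those of \cite{LNSS}, and the lower bound for quadratic Hamiltonians is from \cite{NNS}.

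\section{Main result}\label{sec:main}

Throughout, $N$ is large. The constants $C,c>0$ do not depend on $N$ or on the energies $z$ and $E$, and they may change from line to line. We write $X\lesssim Y$ for $X\le CY$, and $X\simeq Y$ if also $Y\lesssim X$. We set
\[
A=\frac{a^*}{8\pi}.
\]
Let $H_0=-\sum_j\Delta_j$ on $L^2_s(\R^{2N})$. In momentum space it is multiplication by $|p|^2$. Define
\[
(\tau\Psi)(x,x_3,\dots,x_N)=\Psi(x,x,x_3,\dots,x_N),\qquad
\cT=\tbinom N2^{1/2}\tau,\qquad V[\Psi]=\|\cT\Psi\|^2 .
\]
Thus $V$ is the form of $\sum_{i<j}\delta(x_i-x_j)$. In momentum space, $\tau$ is $(2\pi)^{-1}$ times the integral over $k=(p_1-p_2)/2$ at fixed $P=p_1+p_2$. Restricting this integral to $2k^2\le E$ defines $\tau_E$, and then $\cT_E$ and $V_E$.

A \emph{charge} is a function $\xi(P,p_3,\dots,p_N)$ which is symmetric in $p_3,\dots,p_N$ and satisfies $\la\xi,\log(2+K)\xi\ra<\infty$, where
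\[
K=\tfrac12P^2+p_3^2+\dots+p_N^2 .
\]
Put $\xi_{ij}(p)=\xi(p_i+p_j,(p_l)_{l\ne i,j})$, so that $\cT^*\xi=(2\pi)^{-1}\binom N2^{-1/2}\sum_{i<j}\xi_{ij}$. For $z>0$ let $G_z=(H_0+z)^{-1}\cT^*$ and
\[
O_z[\xi]=\frac2\pi\sum_{\{i,j\}\neq\{1,2\}}\int\frac{\overline{\xi_{12}}\,\xi_{ij}}{|p|^2+z}\,dp,
\qquad
T_z[\xi]=O_z[\xi]-\la\xi,\log(1+K/z)\xi\ra .
\]
We also use $O_z$ for $z=0$.

\begin{definition}
Let $B_2>0$. For $\Psi=\phi+G_z\xi$, with $\phi\in H^1(\R^{2N})$ symmetric and $\xi$ a charge, define $\mathcal E_N[\Psi]$ by
\begin{equation}\label{form}
\mathcal E_N[\Psi]+z\|\Psi\|^2=\la\phi,(H_0+z)\phi\ra+\frac1{8\pi}\Big(\log\frac z{B_2}\,\|\xi\|^2-T_z[\xi]\Big).
\end{equation}
This form and its domain do not depend on $z$, and the form is closed and bounded below \cite{DFT}. Its operator is $H_N$, and $B_N=-\inf\sigma(H_N)$.
\end{definition}

\begin{definition}
Let $q=1-|Q\ra\la Q|$. On the Fock space over $qL^2(\R^2)$, with annihilation operators $b_x$ and number operator $\cN$, let
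\[
\bB_E=\dG\big(q(1-\Delta-2a^*Q^2)q\big)-\frac{a^*}2\iint k_E(x,x')\,(b_x^*b_{x'}^*+b_xb_{x'})\,dx\,dx',
\]
where $k_E=\tau_E^*\tau_E(Q\otimes Q)$. Fix a sufficiently small universal constant $\delta>0$ and set
\[
\fe(E)=\inf\sigma(\bB_E+E^{-\delta}\cN),\qquad
\te(E)=\fe(E)+A\log E,\qquad
\fe_*=\liminf_{E\to\infty}\te(E).
\]
\end{definition}

The term $E^{-\delta}\cN$ only regularizes the zero modes due to translations and dilations. We write $\gamma^{(k)}_\Psi$ for the $k$-particle reduced density matrix of $\Psi$. Our result is the following.

\begin{theorem}\label{theo}
\leavevmode
\begin{enumerate}
\item[(a)] (Binding energy) The number $\fe_*$ is finite, and for some $c>0$
\[
\log\frac{B_N}{B_2}=\frac{N-1-\fe_*}{A}+\log A-1+O(N^{-c}).
\]
\item[(b)] (Condensation in the soliton) Let $\lambda_N=(A/B_N)^{1/2}$. Let $\Psi_N$ be normalized with $\mathcal E_N[\Psi_N]/B_N\to-1$, and let $\Psi_{N,t}=e^{-itH_N}\Psi_N$. Then, for every $k$,
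\[
\lim_{N\to\infty}\ \sup_{t\in\R}\ \inf_\mu\ \Tr\Big|\gamma^{(k)}_{\Psi_{N,t}}-\int|Q_{\lambda_N,y}^{\otimes k}\ra\la Q_{\lambda_N,y}^{\otimes k}|\,d\mu(y)\Big|=0,
\]
where $\mu$ runs over the probability measures on $\R^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
\leavevmode
\begin{enumerate}
\item Both limits in \eqref{HSconj} follow at once. More precisely, $e^{-8\pi N/a^*}B_N/B_2$ has a finite positive limit. Part (a) also shows that $\fe_*$ does not depend on $\delta$.
\item If $B_2$ depends on $N$, then $H_N$ is stable of the second kind if and only if $B_2\lesssim Ne^{-8\pi N/a^*}$.
\item The soliton is an unstable solution of \eqref{nls}, since there are blow-up solutions with data arbitrarily close to it \cite{W83}. By (b), the $N$-body states that realize it keep their shape and their width for all times. The average over $y$ cannot be dropped, because $H_N$ is translation invariant.
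\item We do not evaluate $\fe_*$ numerically. The computation in \cite{Pet} gives about $-1.91$ for the constant term of $\log(B_N/B_2)$. We also do not treat limits in which the range tends to zero together with $1/N$.
\end{enumerate}
\end{remark}

\section{Proof of Theorem \ref{theo} (a)}

\begin{notation}
\leavevmode
\begin{enumerate}
\item Let $m_N=\sup_{\|\xi\|=1}T_z[\xi]$. It is finite by Lemma~\ref{lem:kernel}, and by scaling it does not depend on $z$. The \emph{defect} of a charge is the nonnegative form
\[
D_z[\xi]=m_N\|\xi\|^2-T_z[\xi].
\]
Multiplying all momenta by $s$ and $z$ by $s^2$ leaves it unchanged.
\item By \eqref{form}, $H_N\ge-z$ if and only if $\log(z/B_2)\ge m_N$. Hence $B_N=B_2e^{m_N}$. We set
\[
b_N=N-1+A\log A-A-Am_N .
\]
Part (a) then states that $b_N=\fe_*+O(N^{-c})$.
\item $\Pi_E$ is the projection onto $H_0\le E$. The modulus $|\xi|$ is taken in momentum space. We write $\la X\ra_\Psi=\la\Psi,X\Psi\ra$.
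\item $\cU(u)=u-A-A\log(u/A)$. This function is nonnegative and vanishes only at $u=A$.
\end{enumerate}
\end{notation}

\begin{definition}
For $0<\vs<1/10$ and $L\ge1$, let $\cS(\vs,L)$ be the set of charges on whose support at least $(1-\vs)N$ of the numbers $|p_3|,\dots,|p_N|$ lie in $[1/L,L]$. Constants may depend on $\vs$ and $L$.
\end{definition}

The theorem rests on three lemmas. The first splits a charge into pieces that live on a single scale.

\begin{lemma}\label{lem:shell}
For every $\vs$ there are $L$ and functions $f_*$, $f_m$ ($m\in\mathbb Z$) of $p_3,\dots,p_N$ with $f_*^2+\sum_mf_m^2=1$ and the following properties. For every charge $\xi$, the piece $f_m\xi$ lies in $\cS(\vs,L)$ after all momenta are multiplied by $2^{-m}$, and
\[
\sum_mD_z[f_m\xi]+cN\|f_*\xi\|^2\le D_z[\xi]+\frac CN\|\xi\|^2 .
\]
\end{lemma}

The second describes such a piece as a mixture of solitons.

\begin{lemma}\label{lem:lower}
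There is a universal $r\ge20$ such that the following holds with $E=N^r$. Let $z>0$, and let $\xi\in\cS(\vs,L)$ be normalized with $d:=D_z[\xi]\le1$. Then there is a measure $\nu$ on pairs $(\lambda,y)$ with $\lambda\simeq1$, of total mass between $1-2\vs-o(1)$ and $1+o(1)$, such that
\begin{equation}\label{lower}
\int\big(\cU(z\lambda^2)+\te(E\lambda^2)-b_N\big)_+\,d\nu\lesssim d+N^{-c}.
\end{equation}
Moreover, there is $\Psi$ with $\|\Psi\|\simeq1$ such that, for each fixed $k$,
\begin{equation}\label{mixture}
\Tr\Big|\gamma^{(k)}_{\Psi/\|\Psi\|}-\int|Q_{\lambda,y}^{\otimes k}\ra\la Q_{\lambda,y}^{\otimes k}|\,d\nu\Big|\le2\vs+o(1).
\end{equation}
If $z=A$, then $\|\Psi-G_z\xi\|^2\lesssim d+1/N$.
\end{lemma}

The third comes from a trial state. We fix $0<\delta\le1/(300r)$.

\begin{lemma}\label{lem:upper}
For $N^2\le E\le N^{3r}$ we have $b_N\le\te(E)+CN^{-c}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theo} (a)]
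Take a normalized charge with defect at most $1/N$ and apply Lemma~\ref{lem:shell} with $\vs=1/20$. After scaling, one of the normalized pieces lies in $\cS(\vs,L)$ and has defect $O(1/N)$. Since $\cU\ge0$, Lemma~\ref{lem:lower} gives $E_N\simeq N^r$ with
\begin{equation}\label{EN}
\te(E_N)\le b_N+CN^{-c}.
\end{equation}
Let $N^{1/2}\le N'\le N^2$. Then Lemma~\ref{lem:upper} applies to $N'$ and $E_N$, so $b_{N'}\le b_N+CN^{-c}$. Exchanging $N$ and $N'$ gives $|b_N-b_{N'}|\lesssim N^{-c}$. Summing along $N,N^2,N^4,\dots$ shows that $b_N=b_\infty+O(N^{-c})$ for some real $b_\infty$. Lemma~\ref{lem:upper} gives $b_\infty\le\fe_*$, and \eqref{EN} gives $\fe_*\le b_\infty$.
\end{proof}

\subsection{Energy estimates}

Let $F\ge0$ be bounded with $F(s)=O(s^{-2})$. Expanding the square and integrating the diagonal term over $k$ gives
\begin{equation}\label{ident}
8\pi\la\cT^*\xi,F(H_0)\cT^*\xi\ra=\Big\la\xi,\int_K^\infty F(s)\,ds\ \xi\Big\ra
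+\frac2\pi\sum_{\{i,j\}\ne\{1,2\}}\int F(|p|^2)\,\overline{\xi_{12}}\,\xi_{ij}\,dp .
\end{equation}
The value of $K$ at the argument of $\xi_{ij}$ is $K_{ij}=|p|^2-\frac12(p_i-p_j)^2$. For $\{i,j\}\ne\{1,2\}$, the unit vectors $(e_1-e_2)/\sqrt2$ and $(e_i-e_j)/\sqrt2$ in $\R^N$ have scalar product of modulus at most $1/2$. Hence
\begin{equation}\label{support}
\max(K_{12},K_{ij})\le|p|^2\le2(K_{12}+K_{ij}).
\end{equation}
In particular, if $\xi$ is supported in $K\le E$, the last term of \eqref{ident} does not depend on the values of $F$ above $4E$.

\begin{lemma}\label{lem:kernel}
\leavevmode
\begin{enumerate}
\item[(a)] $V[\Psi]\lesssim NE\|\Psi\|^2$ for $\Psi\in\ran\Pi_E$. For $E\ge2$ we have $\tau_E^*\tau_E\lesssim\log E\,(1-\Delta_1)$, and hence $V_E[\Psi]\lesssim N\log E\,\la H_0+N\ra_\Psi$ for all symmetric $\Psi$.
\item[(b)] Let $1_j$ be the indicator of $2^j\le K<2^{j+1}$. Then $\|1_jO_01_{j'}\|\lesssim N2^{-|j-j'|/6}$. In particular $\|O_0\|\lesssim N$.
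\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Cauchy--Schwarz inequality in $k$ gives
\[
\|\tau\Psi\|^2\lesssim u^{-1}\la(p_1^2+u)(p_2^2+u)\ra_\Psi\qquad(u>0).
\]
Take $u=E/N$. By symmetry, the expectation is at most $C(E/N)^2\|\Psi\|^2$. The second claim follows in the same way from $\int_{2k^2\le E}(1+p_1^2)^{-1}dk\lesssim\log E$.

(b) Let $\xi=1_j\xi$ and $\xi'=1_{j'}\xi'$ be nonnegative and normalized, with $E=2^j\ge E'=2^{j'}$. By \eqref{support}, only $E\le|p|^2\le8E$ contributes to $\la\xi,O_0\xi'\ra$. Let $\Pi$ project onto this set. By (a),
\[
\la\xi,O_0\xi'\ra\le8\pi E^{-1}\|\Pi\cT^*\xi\|\,\|\Pi\cT^*\xi'\|\lesssim N .
\]
If $E\ge8E'$, then \eqref{ident} and \eqref{support} give $\|\Pi\cT^*\xi'\|^2\lesssim E$, so the bound improves to $CN^{1/2}$. We can also estimate each pair separately. At fixed argument of $\xi_{12}$, the set of $k$ with $K_{il}<2E'$ has area $O(E')$. At fixed argument of $\xi'_{il}$, the set of relative momenta with $|p|^2\le8E$ has area $O(E)$. By Cauchy--Schwarz, each pair $\{i,l\}$ contributes at most $C(E'/E)^{1/2}$, and the total is at most $CN^2(E'/E)^{1/2}$. Take the geometric mean of the last two bounds with weights $2/3$ and $1/3$.
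\end{proof}

The kernel of $O_z$ is nonnegative and is dominated by that of $O_0$. Let $f=(f_a)$ be a family of real functions of $\mathbf p=(P,p_3,\dots,p_N)$ with $|f|=1$. Then
\begin{equation}\label{IMS}
\Big|\sum_aO_z[f_a\xi]-O_z[\xi]\Big|\le\frac12\iint O_0(\mathbf p,\mathbf p')\,|f(\mathbf p)-f(\mathbf p')|^2\,|\xi(\mathbf p)|\,|\xi(\mathbf p')|\,d\mathbf p\,d\mathbf p' ,
\end{equation}
and the same bound holds for $D_z$ in place of $O_z$.

\begin{lemma}\label{lem:cut}
Let $z>0$ and let $\Psi$ be symmetric.
\begin{enumerate}
\item[(a)] If $\Ps\in\ran\Pi_E$, then $8\pi V[\Psi]\le\big(m_N+\log(1+E/z)\big)\la H_0+z\ra_\Psi$.
\item[(b)] If $\Psi$ is supported in $E_1\le H_0\le E$, then $V[\Psi]\lesssim(N+\log(E/E_1))\la H_0\ra_\Psi$.
\item[(c)] If $\Psi\in H^2$ and $E\ge2$, then $8\pi V_E[\Psi]\le\big(m_N+\log(1+(E+\bar K)/z)\big)\la H_0+z\ra_\Psi$, where
\[
\bar K=\frac{\|K^{1/2}\cT_E\Psi\|^2}{V_E[\Psi]}\lesssim\frac{N\log E\,\la(H_0+N)H_0\ra_\Psi}{V_E[\Psi]} .
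\]
\item[(d)] $m_N\ge N/A-C\log N$.
\item[(e)] $z\|G_z\xi\|^2\lesssim D_z[\xi]+\|\xi\|^2$ for every charge $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The charge $\xi=\cT\Psi$ is supported in $K\le E$. By Cauchy--Schwarz,
\[
V[\Psi]^2=|\la\Pi_E\cT^*\xi,\Psi\ra|^2\le\la H_0+z\ra_\Psi\,\|(H_0+z)^{-1/2}\Pi_E\cT^*\xi\|^2 .
\]
By \eqref{ident}, $8\pi$ times the last factor is at most
\[
O_z[|\xi|]+\Big\la\log\frac{E+z}{K+z}\Big\ra_\xi=T_z[|\xi|]+\log(1+E/z)\|\xi\|^2 .
\]
(b) Argue in the same way with $z=0$, and use $\|O_0\|\lesssim N$.

(c) Take $\xi=\cT_E\Psi$. The diagonal term is now $\log((K+E+z)/(K+z))$, and the first bound follows from Jensen's inequality. The bound on $\bar K$ follows from $K_{12}\le|p|^2$ and Lemma~\ref{lem:kernel}(a).

(d) Apply (c) to $Q^{\otimes N}$ with $z=1$ and $E=N^2$. Here $V_E=N(N-1)/a^*+O(1)$, $\la H_0\ra=N$ and $\bar K\lesssim N\log N$.

(e) Use \eqref{ident} with $F(s)=\frac z2(s+z)^{-1}(s+z/2)^{-1}$. It gives
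\[
4\pi z\|G_z\xi\|^2\le T_{z/2}[\xi]-T_z[\xi]+\log2\,\|\xi\|^2\le D_z[\xi]+\log2\,\|\xi\|^2 .\qedhere
\]
\end{proof}

We next need an $N$-body form of \eqref{GN}. For normalized $\Psi$, let $Z=(x_2,\dots,x_N)$ be distributed according to $|\Psi|^2$, and let $\E$ denote the expectation. Define
\[
\psi_Z=\frac{\Psi(\cdot,Z)}{\|\Psi(\cdot,Z)\|},\qquad\rho_Z=|\psi_Z|^2,\qquad e_Z=\frac1{N-1}\sum_{j\ge2}\delta_{x_j}.
\]
Let $w$ have Fourier symbol $(1+\mu^2k^2)^{-2}$ with $\mu=N^{-4/9}$. Then $w\ge0$, $\int w=1$ and $w(0)\lesssim\mu^{-2}$. Put $\cW(\rho,\rho')=\iint w(x-x')\,d\rho(x)\,d\rho'(x')$ and $\cW(\rho)=\cW(\rho,\rho)$. Finally, let $\dist(\psi)$ be the $L^2$ distance of $\psi$ from the set of all $e^{i\theta}Q_{\lambda,y}$.

\begin{lemma}\label{lem:GN}
Let $\Theta\ge1$, and let $\Psi\in\ran\Pi_{\Theta N}$ be symmetric and normalized. Then
\begin{equation}\label{NGN}
\|\tau\Psi\|^2+c\,\E\big[\|\nabla\psi_Z\|^2\dist(\psi_Z)^2+\cW(\rho_Z-e_Z)\big]\le\frac2{a^*N}\la H_0\ra_\Psi+C\Theta^2N^{-1/9}.
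\end{equation}
In particular, for every $n$ and $E$ and every symmetric $n$-particle function $\Psi\in\ran\Pi_E$,
\begin{equation}\label{nGN}
V[\Psi]\le\frac n{a^*}\la H_0\ra_\Psi+Cn^{8/9}E\|\Psi\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau_x$ be the restriction to $x_1-x_2=x$. We have $|e^{ikx}-1|^2\lesssim|k|^{1/2}|x|^{1/2}$, and $\int|k|^{1/2}(1+p_1^2)^{-1}(1+p_2^2)^{-1}dk$ is bounded uniformly in $P$. Hence $\|\tau\Psi\|\lesssim\Theta$ and $\|\tau_x\Psi-\tau\Psi\|\lesssim\Theta|x|^{1/4}$. Therefore $\bar w:=\la w(x_1-x_2)\ra_\Psi\ge\|\tau\Psi\|^2-C\Theta^2\mu^{1/4}$. By symmetry,
\[
\E\,\cW(\rho_Z,e_Z)=\bar w,\qquad \E\,\cW(e_Z)\le\bar w+\frac{w(0)}{N-1}.
\]
Expanding $\cW(\rho_Z-e_Z)$ and using $\cW(\rho_Z)\le\|\psi_Z\|_4^4$, we obtain
\[
\bar w+\E\,\cW(\rho_Z-e_Z)\le\E\|\psi_Z\|_4^4+CN^{-1/9}.
\]
Now \eqref{NGN} follows from Lemma~\ref{lem:soliton}(b) and $\E\|\nabla\psi_Z\|^2=\la H_0\ra_\Psi/N$. For \eqref{nGN}, scale so that $E=n$. Bounded $n$ is covered by Lemma~\ref{lem:kernel}(a).
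\end{proof}

\begin{lemma}\label{lem:gap}
For $0<s\le1/2$ there is $\kappa>0$ with the following property. Suppose that on the support of $\xi$ at least $sN$ of the momenta satisfy $p_j^2\le\kappa K/N$. Then $O_0[\xi]\le(1-s/2)(N/A)\|\xi\|^2$.
\end{lemma}

\begin{proof}
We may assume $\xi\ge0$. Localize $\log K$ smoothly to intervals of length $\ell$. By \eqref{IMS} and Lemma~\ref{lem:kernel}(b), this costs at most $CN\ell^{-2}\|\xi\|^2$. Fix $\ell$ so that $C\ell^{-2}\le s/(4A)$. After scaling, it remains to treat a normalized $\xi$ supported in $N\le K\le e^\ell N$.

Let $\Theta=4e^\ell$ and $\Psi=H_0^{-1}\Pi_{\Theta N}\cT^*\xi$. Then $\la H_0\ra_\Psi=\la\xi,\cT\Psi\ra\le V[\Psi]^{1/2}$. By \eqref{ident} and \eqref{support},
\[
O_0[\xi]\le8\pi\la H_0\ra_\Psi\le8\pi V[\Psi]/\la H_0\ra_\Psi .
\]
Call a particle slow if $p_j^2\le\kappa\Theta$. On the support of $\Psi$ we have $H_0\ge N$, and at least $sN$ particles are slow. By Cauchy--Schwarz in $k$, projecting particles $1$ and $2$ onto non-slow momenta changes $\tau\Psi$ by at most $C(\kappa\Theta)^{1/2}\|\Psi\|$. The interaction with these projections is diagonal in the set of slow particles and in their momenta. In each such sector we apply \eqref{nGN} to the other $n\le(1-s)N$ particles. This gives
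\[
V[\Psi]^{1/2}\le\Big(\frac{1-s}{a^*}+C\Theta N^{-1/9}\Big)^{1/2}\big(N\la H_0\ra_\Psi\big)^{1/2}+C\big(\kappa\Theta N\la H_0\ra_\Psi\big)^{1/2}.
\]
For small $\kappa$ the right side is at most $((1-3s/4)N\la H_0\ra_\Psi/a^*)^{1/2}$.
\end{proof}

We will use the following construction twice. Let $F_a$ be functions with values in $[0,1]$, of which boundedly many are nonzero at each point. Set
\begin{equation}\label{recipe}
I=\sum_aF_a^2,\qquad J=\big(I+(1-I)_+^2\big)^{1/2},\qquad f_a=\frac{F_a}J,\qquad f_*=\frac{(1-I)_+}J .
\end{equation}
Then $f_*^2+\sum_af_a^2=1$, the map $(F_a)\mapsto(f_*,f_a)$ is Lipschitz, and $f_*=0$ wherever some $F_a$ equals $1$.

\begin{proof}[Proof of Lemma \ref{lem:shell}]
Let $Nn_m$ be the number of $j\ge3$ with $2^m/L\le|p_j|\le2^mL$. Let $F$ be smooth, with $F=0$ on $[0,1-\vs]$ and $F=1$ on $[1-\vs/2,1]$. Apply \eqref{recipe} to $F_m=F(n_m)$. The kernel of $O_0$ exchanges at most two of the momenta $p_3,\dots,p_N$, so it changes $n_m$ by at most $2/N$. The error in \eqref{IMS} is therefore at most $CN^{-2}\|O_0\|\|\xi\|^2\lesssim\|\xi\|^2/N$.

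At a point in the support of $f_*$, choose $m$ with $4^m\simeq K/N$. Then $n_m\le1-\vs/2$, and at most $CN/L^2$ momenta exceed $2^mL$. So for large $L$, at least $\vs N/4$ momenta satisfy $p_j^2\le CK/(L^2N)$. Increasing $L$ further, Lemmas~\ref{lem:gap} and \ref{lem:cut}(d) give $D_z[f_*\xi]\ge cN\|f_*\xi\|^2$.
\end{proof}

\begin{lemma}\label{lem:tail}
There is a universal $\alpha\in(0,1/12]$ with the following property. Let $\xi\in\cS(\vs,L)$ be normalized, let $K_1\ge N$, and put $\theta=\min\{\pi/2,(K/K_1)^\alpha\}$. Then
\[
D_z[\xi\cos\theta]+cN\|\xi\sin\theta\|^2\le D_z[\xi]+CN(N/K_1)^{2\alpha}.
\]
\end{lemma}

\begin{proof}
We have $|\theta(K)-\theta(K')|^2\le4\theta(K)\theta(K')\sinh^2(\frac\alpha2\log(K/K'))$. By Lemma~\ref{lem:kernel}(b), the error in \eqref{IMS} for the pair $(\cos\theta,\sin\theta)$ is at most $C\alpha^2N\|\xi\sin\theta\|^2$, with a universal $C$.

Take $\kappa$ from Lemma~\ref{lem:gap} with $s=1/2$. That lemma applies to the part of $\xi\sin\theta$ with $K\ge L^2N/\kappa$. The remaining part has norm $O((N/K_1)^\alpha)$. Together with Lemma~\ref{lem:cut}(d), this gives
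\[
D_z[\xi\sin\theta]\ge\frac N{8A}\|\xi\sin\theta\|^2-CN(N/K_1)^{2\alpha}.
\]
Choose $\alpha$ small.
\end{proof}

\subsection{Expansion around the soliton}

Every symmetric $\Psi$ can be written uniquely as $\Psi=\sum_nQ^{\otimes(N-n)}\otimes_s\chi_n$ with $\chi_n\in(qL^2)^{\otimes_sn}$. We call $\chi=(\chi_n)$ its excitation vector. The map $\Psi\mapsto\chi$ is isometric. It replaces $a^*(Q)a(Q)$ by $N-\cN$, and $a^*(f)a(Q)$ by $b^*(f)\sqrt{N-\cN}$ for $f\perp Q$ \cite{LNSS}. Let
\[
\cK=\dG(q(1-\Delta)q),\qquad R_0=\|xQ\|,\qquad X_i=b(g_i)+b^*(g_i)\quad(i=1,2,3),
\]
where $g_1,g_2,g_3$ are $x^{(1)}Q$, $x^{(2)}Q$ and $(|x|^2-R_0^2)Q$.

\begin{lemma}\label{lem:expand}
Let $N^2\le E\le N^{3r}$, and let $g=a^*(1-\varepsilon)/(N-1)$ with $|\varepsilon|\le1/2$. If $\chi$ is supported in $\cN\le M$, where $1\le M\le N/2$, then
\begin{multline*}
\big|\la H_0\ra_\Psi-gV_E[\Psi]-\varepsilon N\|\chi\|^2-\la\bB_E\ra_\chi\big|\\
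\lesssim\sqrt N|\varepsilon|\,\|\chi\|\,\|\cN^{1/2}\chi\|+\big(|\varepsilon|+\sqrt{M/N}\big)\log N\,\la\cK+1\ra_\chi .
\end{multline*}
\end{lemma}

\begin{proof}
Since $\hat Q$ is a Schwartz function, $\|\tau_E(Q\otimes f)-Qf\|\lesssim E^{-1/2}\|f\|_{H^1}$. For $f=Q$ the difference is smaller than any power of $1/E$. So we may replace $\tau_E$ by $\tau$ in all terms in which each pair of particles contains a factor $Q$. We sort the terms of $H_0+N-gV_E$ by the number of operators $b$ and $b^*$.

The terms with none give
\[
2(N-\cN)-(1-\varepsilon)\frac{(N-\cN)(N-\cN-1)}{N-1}=N+\varepsilon N+O\big((|\varepsilon|+M/N)\cN\big).
\]
Since $(1-\Delta)Q=a^*Q^3$, the linear terms give
\[
a^*\sqrt{N-\cN}\,\Big(1-(1-\varepsilon)\frac{N-1-\cN}{N-1}\Big)b(qQ^3)+\text{h.c.}
\]
The bracket is $O(|\varepsilon|+\cN/N)$, so they are bounded as claimed.

The quadratic terms are those of $\bB_E$, with the interaction multiplied by factors $1+O(|\varepsilon|+M/N)$. By Lemma~\ref{lem:kernel}(a), $\|(1-\Delta_1)^{-1/2}k_E\|^2\lesssim\log E$. Hence, by Cauchy--Schwarz, the pairing terms are bounded by $C(\log E)^{1/2}(\cK+1)$, also after such factors are inserted.

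By Lemma~\ref{lem:kernel}(a), the quartic term is at most $CN^{-1}\log E\,\cN\cK\lesssim(M/N)\log N\,\cK$ in modulus. By Cauchy--Schwarz for the nonnegative operator $\tau_E^*\tau_E$, the cubic terms are bounded by the geometric mean of this quantity and $C\cN$.
\end{proof}

\begin{lemma}\label{lem:coer}
For large $E$,
\[
\bB_E+\sum_iX_i^2\ge c\cK-C\log E,\qquad \bB_E+E^{-\delta}\cN\ge cE^{-\delta}\cK-C\log E .
\]
In particular $|\fe(E)|\lesssim\log E$.
\end{lemma}

\begin{proof}
Let $h>0$ and $k$ be real symmetric operators on $qL^2$ with $\pm k\le h$. Then $kh^{-1}k\le h$. Expanding $\int c_x^*c_x\,dx\ge0$ for $c=h^{1/2}b+h^{-1/2}kb^*$ gives, as in \cite{NNS},
\begin{equation}\label{quad}
\dG(h)+\frac12\iint k(x,x')(b_x^*b_{x'}^*+b_xb_{x'})\ge-\frac12\Tr(kh^{-1}k).
\end{equation}
As a form on $H^1$, the operator with kernel $k_E$ differs from $Q^2$ by $O(E^{-1/2})(1-\Delta)$. So for $\bB_E$ the operators $h\pm k$ are, up to this error, the operators $L_\pm$ of Lemma~\ref{lem:soliton}.

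Adding $\sum_iX_i^2$ adds $4\sum_i|g_i\ra\la g_i|$ to $h+k$, and a nonnegative constant. Adding $E^{-\delta}\cN$ adds $E^{-\delta}$ to $h\pm k$. Note that $L_\pm\ge0$ and $L_\pm\ge1-\Delta-C$ on $qL^2$. By this and Lemma~\ref{lem:soliton}(a), the condition $\pm k\le h$ still holds after we subtract $c\cK$ in the first case and $cE^{-\delta}\cK$ in the second. In both cases $h\gtrsim q(1-\Delta)q$, so $\Tr(kh^{-1}k)\lesssim\log E$. The vacuum shows that $\fe(E)\le0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
By Lemma~\ref{lem:coer}, approximate ground states of $\bB_E+E^{-\delta}\cN$ satisfy $\la\cK\ra\lesssim E^\delta\log E\le N^{1/50}$. Let $M=N^{1/4}$, and localize such a state with smooth functions $F_1(\cN/M)$ and $F_2(\cN/M)$, where $F_1^2+F_2^2=1$, $F_1=1$ on $[0,1/2]$ and $F_1=0$ on $[1,\infty)$. The operator changes $\cN$ by at most two, so this costs $O(M^{-2}\log N\,\la\cK+1\ra)$. The compression of $\bB_E+E^{-\delta}\cN$ to $\cN\le M$ thus has spectrum below $\fe(E)+CN^{-c}$.

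Take a normalized $\chi$ in the corresponding spectral subspace. Then $\la\cK\ra_\chi\lesssim N^{1/50}$. On $\cN\le M$, all terms of the operator other than $\cK$ have norm $O(M\sqrt E)$, so $\|\cK\chi\|\lesssim M\sqrt E$. The function $\Psi$ with excitation vector $\chi$ therefore satisfies $\la H_0\ra_\Psi\simeq N$ and $\|H_0\Psi\|^2\lesssim N^{1/2}E$.

Define $g$ by
\[
a^*/g=N-1+Y,\qquad Y=-A-\fe(E)-N^{-c'},
\]
with a small $c'>0$. Then $Y=O(\log N)$ and $\varepsilon N=Y+O(N^{-1}\log^2N)$. Lemma~\ref{lem:expand} gives $\la H_0+A\ra_\Psi<gV_E[\Psi]$. In particular $V_E[\Psi]\gtrsim N^2$, and so $\bar K\lesssim EN^{-1/2}\log N$. Lemma~\ref{lem:cut}(c) with $z=A$ now yields
\[
N-1+Y=A\,\frac{8\pi}g\le Am_N+A\log(E/A)+CN^{-c}.
\]
This is the claim.
\end{proof}

\subsection{Proof of Lemma \ref{lem:lower}}

Let $r=20+1/\alpha$, $E=N^r$ and $E_0=E(1-1/N)$. Define
\begin{equation}\label{defh}
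\frac{8\pi}g=m_N+\log(1+E/z),\qquad h[\Phi]=\la H_0+z\ra_\Phi-gV[\Phi].
\end{equation}
By Lemma~\ref{lem:cut}(a), $h\ge0$ on $\ran\Pi_E$. We will construct a vector on which $h$ almost vanishes and cut it into pieces that stay in $\ran\Pi_E$. Then $h$ almost vanishes on the pieces as well.

\medskip
\noindent\emph{Step 1: Passing to a wave function.}
Use Lemma~\ref{lem:tail} with $K_1=N^{1+1/\alpha}$, and let $\xi'$ be the normalization of $\xi\cos\theta$. It is supported in $K\le E_0/4$, and
\[
d':=D_z[\xi']\lesssim d+1/N,\qquad \|\xi-\xi'\|^2\lesssim1/N .
\]
Put
\[
\Psi=(H_0+z)^{-1}\Pi_{E_0}\cT^*\xi',\qquad\Gamma=\la H_0+z\ra_\Psi=\la\xi',\cT\Psi\ra .
\]
If $z=A$, Lemma~\ref{lem:cut}(e) and \eqref{ident} give $\|\Psi-G_z\xi\|^2\lesssim d+1/N$, as asserted.

On the support of $\Psi$, at least $(1-\vs)N$ momenta have modulus in $[1/L,L]$. In particular $H_0\gtrsim N$ there. By \eqref{ident} and \eqref{support},
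\begin{equation}\label{Gamma}
8\pi\Gamma=m_N-d'+\log(1+E_0/z).
\end{equation}
So $\Gamma\gtrsim N$. Also $\Gamma\lesssim\|O_0\|+\log E\lesssim N$ by \eqref{ident}. Since $V[\Psi]\ge\Gamma^2$ and $g\Gamma\le1$,
\begin{equation}\label{hsmall}
h[\Psi]\le\Gamma(1-g\Gamma)\lesssim d+1/N .
\end{equation}

For $1\le t\le N$, split $\Psi=\Psi_<+\Psi_>$ sharply at $H_0=4tN$. By Lemma~\ref{lem:tail}, the part of $\xi'$ with $K>tN$ has squared norm $O(t^{-2\alpha})$. The rest of $\xi'$ contributes to $\la H_0+z\ra_{\Psi_>}$ only through the diagonal term of \eqref{ident}. With Lemma~\ref{lem:cut}(b) we obtain
\begin{equation}\label{tails}
\la H_0\ra_{\Psi_>}\lesssim Nt^{-2\alpha},\qquad V[\Psi_>]\lesssim N^2t^{-2\alpha}.
\end{equation}
On the other hand, $V[\Psi_<]\lesssim tN^2\|\Psi\|^2$. Taking $t$ to be a large constant and using $V[\Psi]\gtrsim N^2$ shows that $\|\Psi\|\gtrsim1$. Also $\|\Psi\|^2\lesssim\Gamma/N\lesssim1$.

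From now on $t=N^{1/40}$. Then \eqref{tails} gives $\|\Psi_>\|\lesssim N^{-c}$ and
\begin{equation}\label{nearopt}
V[\Psi_<]\ge\Gamma^2-CN^{2-c},\qquad\la H_0\ra_{\Psi_<}\le\Gamma,\qquad\Gamma\ge N/a^*-C\log N .
\end{equation}
With \eqref{nGN}, this also gives $\Gamma\le N/a^*+CN^{1-c}$. Write $g=a^*(1-\varepsilon)/(N-1)$. By \eqref{defh}, \eqref{Gamma} and Lemma~\ref{lem:cut}(d),
\begin{equation}\label{eps}
-CN^{-1}\log N\le\varepsilon\le CN^{-c}.
\end{equation}
In the remaining steps $\Psi$ and $\Psi_<$ are normalized.

\medskip
\noindent\emph{Step 2: Condensation.}
Apply \eqref{NGN} to $\Psi_<$ with $\Theta=4t$, and use \eqref{nearopt}. With probability $1-O(N^{-c})$,
\[
\|\nabla\psi_Z\|^2\dist(\psi_Z)^2+\cW(\rho_Z-e_Z)\le N^{-c}.
\]
We call such $Z$ typical. For typical $Z$,
\begin{equation}\label{emp}
\Big|\int u\,d(e_Z-\rho_Z)\Big|\lesssim N^{-c}\|u\|_{H^2}\qquad\text{for all }u\in H^2(\R^2).
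\end{equation}
If in addition $\|\nabla\psi_Z\|\gtrsim1$, then $\psi_Z$ is within $O(N^{-c})$ of a soliton $Q_{\lambda(Z),\zeta(Z)}$, up to a phase.

The expected mass of $\hat\psi_Z$ in $1/L\le|p|\le L$ is at least $1-\vs$. So with probability at least $1-2\vs$, this mass is at least $1/2$. For typical $Z$, this forces $\|\nabla\psi_Z\|\gtrsim1$, and then $\lambda(Z)\simeq1$. Hence, with probability at least $1-2\vs-o(1)$,
\begin{equation}\label{event}
\text{$Z$ is typical, $\psi_Z$ is close to $Q_{\lambda(Z),\zeta(Z)}$, and }C_0^{-1}\le\lambda(Z)\le C_0 .
\end{equation}

\medskip
\noindent\emph{Step 3: Localizing the center and the width.}
Let $\omega$ be a smooth radial cutoff with values in $[0,1]$, equal to $1$ on the unit disc and supported in the disc of radius $2$. For $y\in\mathbb Z^2$ let
\[
n_y=\frac1N\sum_j\omega\Big(\frac{x_j-y}\ell\Big),\qquad
\mathbf m_y=\frac1N\sum_j\big(x_j-y,\ |x_j-y|^2\big)\,\omega\Big(\frac{x_j-y}{\log^2N}\Big)\in\R^3 .
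\]
Choose the constant $\ell$ so large that on the event \eqref{event} some $n_y$ exceeds $0.95$. Apply \eqref{recipe} to $F(n_y)$, where $F$ is smooth, $F=0$ below $0.9$ and $F=1$ above $0.95$. Refine the resulting partition by setting
\[
f_{y,\mathbf t}=f_y\,\vartheta^{-3/2}\eta\big((\mathbf m_y-\mathbf t)/\vartheta\big),\qquad
\mathbf t\in\R^3,\qquad\vartheta^2=N^{\sigma-1}.
\]
Here $\eta\in C_c^\infty(\R^3)$ is real and normalized in $L^2$. The constant $\sigma>0$ is chosen small compared with $\delta$ and with the exponents $c$ obtained from Steps 1 and 2. The family $f=(f_*,f_{y,\mathbf t})$ is a symmetric function of the positions with values in a Hilbert space. It satisfies
\begin{equation}\label{grad}
|f|=1,\qquad\sum_j|\nabla_jf|^2\lesssim N^{-\sigma}\log^4N .
\end{equation}
Moving one particle arbitrarily changes $f$ by $O(N^{-1/3})$.

To preserve the momentum cutoff, we convolve $f$ in each variable with a probability density whose Fourier transform is supported in $|p|\le N^5$ and whose second moment is $O(N^{-10})$. The result $\tilde f$ satisfies $|\tilde f-f|\lesssim N^{-4}$ and the gradient bound in \eqref{grad}. Also $\nabla|\tilde f|^2=O(N^{-4})$, because $f\cdot\nabla f=0$. The pieces $\Phi_{y,\mathbf t}=\tilde f_{y,\mathbf t}\Psi$ and $\tilde f_*\Psi$ are supported in $H_0\le(\sqrt{E_0}+N^6)^2\le E-N^4$. The interaction commutes with functions of the positions. So the IMS formula and \eqref{hsmall} bound the total of $h$ over all pieces by $C(d+N^{-\sigma/2})$.

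Call $(y,\mathbf t)$ \emph{good} if
\[
\mathbf t=\big(\zeta-y,\ |\zeta-y|^2+R_0^2\lambda^2\big)\qquad\text{with}\quad C_1^{-1}\le\lambda\le C_1,\quad|\zeta-y|\le C_1,
\]
where $C_1$ is a large constant. A good index determines $(\lambda,\zeta)$. We write $\sum'$ for the sum over $y$ and the integral over $\mathbf t$, restricted to good indices.

Suppose $Z$ is typical and $f_{y,\mathbf t}(x_1,Z)\ne0$. By \eqref{emp}, $\rho_Z$ has mass at least $0.8$ within distance $2\ell$ of $y$. Hence $\|\nabla\psi_Z\|\gtrsim1$, so $\psi_Z$ is close to a soliton, and $\lambda(Z)+|\zeta(Z)-y|\lesssim1$. Using \eqref{emp} again, with the exponential decay of $Q$,
\[
\mathbf t=\big(\zeta(Z)-y,\ |\zeta(Z)-y|^2+R_0^2\lambda(Z)^2\big)+O(N^{-c}).
\]
This has two consequences. On the event \eqref{event}, $f_*$ vanishes and only good indices occur. For good indices and typical $Z$, $\psi_Z$ is within $O(N^{-c})$ of $Q_{\lambda,\zeta}$, up to a phase. Let $q_1^{\lambda,\zeta}$ project particle $1$ onto the orthogonal complement of $Q_{\lambda,\zeta}$. Since $f$ depends on $x_1$ only up to $O(N^{-1/3})$, we conclude that
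\begin{equation}\label{pieces}
{\sum}'\|\Phi_{y,\mathbf t}\|^2\ge1-2\vs-o(1),\qquad
{\sum}'\|q_1^{\lambda,\zeta}\Phi_{y,\mathbf t}\|^2\lesssim N^{-c_1}.
\end{equation}
Here $0<c_1<1/2$ does not depend on $\sigma$. By Jensen's inequality for the convolution, we also have
\begin{equation}\label{moments}
{\sum}'\big\||\mathbf m_y-\mathbf t|\,\Phi_{y,\mathbf t}\big\|^2\lesssim\vartheta^2 .
\end{equation}

\medskip
\noindent\emph{Step 4: Restricting the number of excitations.}
Fix a good index. Cut off the Fourier transform of $Q_{\lambda,\zeta}$ at $|p|=N$, normalize the result, and let $\cN'$ count the particles orthogonal to it. The operator $\cN'$ commutes with the kinetic energy of the momenta above $N$. So functions of $\cN'$ raise the bound on $H_0$ by at most $N^3$, and they map $\Phi_{y,\mathbf t}$ into $\ran\Pi_E$. On this space $V=V_E$.

Let $M=N^{1-c_1/2}$, and localize with $F_1(\cN'/M)$ and $F_2(\cN'/M)$ as in the proof of Lemma~\ref{lem:upper}. The operator of the form $H_0-gV_E$ changes $\cN'$ by at most two. By Lemma~\ref{lem:kernel}(a) it is bounded by $C\log N\,(H_0+N)$. The total cost is therefore $O(M^{-2}N\log N)=O(N^{-c})$. Put $\Phi'_{y,\mathbf t}=F_1(\cN'/M)\Phi_{y,\mathbf t}$. Since $h\ge0$ on all pieces,
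\begin{equation}\label{hpieces}
{\sum}'h[\Phi'_{y,\mathbf t}]\lesssim d+N^{-c},\qquad
{\sum}'\|\Phi_{y,\mathbf t}-\Phi'_{y,\mathbf t}\|^2\lesssim N^{-c},
\end{equation}
where the second bound follows from \eqref{pieces}.

Now translate and rescale each piece so that its soliton becomes $Q$. A one-body unitary, which differs from the identity by less than any power of $1/N$ in every Sobolev norm, maps the truncated soliton to $Q$. Its effect on all quantities below is negligible. We obtain excitation vectors $\chi=\chi_{y,\mathbf t}$ supported in $\cN\le M$. In the new units, $\lambda^2h$ is the form of $H_0+z\lambda^2-gV_{E\lambda^2}$.

Let $\nu$ be the image of the weights $\|\chi_{y,\mathbf t}\|^2$ under $(y,\mathbf t)\mapsto(\lambda,\zeta)$. Its total mass is as claimed. Since $f$ depends only weakly on $x_1,\dots,x_k$, the $k$-particle density matrices of all pieces add up to $\gamma^{(k)}_\Psi$, up to $o(1)$ in trace norm. Hence \eqref{mixture} follows from \eqref{pieces} and \eqref{hpieces}.

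Three linear combinations of the components of $N(\mathbf m_y-\mathbf t)$, with bounded coefficients, have the form $\dG(u_i)$ in the new units. Here $|u_i|\lesssim\log^4N$, and $u_iQ=g_i$ on a disc of radius $c\log^2N$. On $\cN\le M$, the operator $N^{-1/2}\dG(u_i)$ acts on excitation vectors as $X_i$, up to an error of norm at most $C\log^4N\,(M/N)^{1/2}\|(\cN+1)^{1/2}\chi\|$. Its commutator with $F_1(\cN'/M)$ has norm $O(M^{-1/2}\log^4N)$. So \eqref{moments} gives
\begin{equation}\label{soft}
{\sum}'\sum_i\|X_i\chi\|^2\lesssim N^\sigma+N^{-c}{\sum}'\la\cK+1\ra_\chi .
\end{equation}

\medskip
\noindent\emph{Step 5: The energy of the pieces.}
By Lemma~\ref{lem:expand} and \eqref{eps},
\begin{multline}\label{final}
\lambda^2h[\Phi'_{y,\mathbf t}]\ge(z\lambda^2+\varepsilon N)\|\chi\|^2+\la\bB_{E\lambda^2}\ra_\chi\\
-C\sqrt N|\varepsilon|\,\|\chi\|\,\|\cN^{1/2}\chi\|-CN^{-c}\la\cK+1\ra_\chi .
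\end{multline}
The exponent $c$ here and in \eqref{soft} does not depend on $\sigma$. We use \eqref{final} twice.

First, insert the first inequality of Lemma~\ref{lem:coer}, sum over good indices, and use \eqref{hpieces} and \eqref{soft}. The term with $\sqrt N|\varepsilon|$ is at most a small multiple of $\la\cK\ra_\chi$ plus $CN\varepsilon^2\|\chi\|^2$. By \eqref{eps}, $N\varepsilon^2=o(N|\varepsilon|)$ and $\varepsilon N\ge-C\log N$. Since $\nu$ has mass at least $1/2$, we obtain
\[
N|\varepsilon|+{\sum}'\la\cK\ra_\chi\lesssim N^\sigma .
\]

For small $\sigma$, the second line of \eqref{final} therefore has total size $O(N^{-c})$, and so does $\sum'E^{-\delta}\la\cN\ra_\chi$. Moreover, by \eqref{defh},
\[
\varepsilon N=\frac{a^*}g-(N-1)+O(N^{2\sigma-1})\ge Am_N-(N-1)+A\log(E/z)-CN^{-c}.
\]
Now use \eqref{final} again, this time with $\bB_{E\lambda^2}\ge\fe(E\lambda^2)-(E\lambda^2)^{-\delta}\cN$. By the definitions of $\cU$, $\te$ and $b_N$,
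\[
z\lambda^2+Am_N-(N-1)+A\log(E/z)+\fe(E\lambda^2)=\cU(z\lambda^2)+\te(E\lambda^2)-b_N .
\]
Sum over the good indices for which this number is positive. Since $h\ge0$ on every piece, \eqref{hpieces} gives \eqref{lower}. \qed

\section{Proof of Theorem \ref{theo} (b)}

The energy is conserved, and the times $t$ may be chosen to depend on $N$. It is thus enough to prove the statement at $t=0$, for every sequence $\Psi_N$ as in the theorem. Scale so that $B_N=A$, that is, $\lambda_N=1$. Write $\Psi_N=\phi+G_A\xi$. Then \eqref{form} reads
\[
\la\phi,(H_0+A)\phi\ra+\frac1{8\pi}D_A[\xi]=\mathcal E_N[\Psi_N]+A\to0 .
\]
So $\phi\to0$ and $\|G_A\xi\|\to1$. By Lemma~\ref{lem:cut}(e), $\|\xi\|\gtrsim1$. After normalizing $\xi$, we have $D_A[\xi]\to0$ and
\begin{equation}\label{psiG}
\Big\|\Psi_N-\frac{G_A\xi}{\|G_A\xi\|}\Big\|\to0 .
\end{equation}
By part (a), $\te(E\lambda^2)-b_N\ge-o(1)$ for $E=N^r$, uniformly for $\lambda\simeq1$. Hence \eqref{lower} implies
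\begin{equation}\label{lowerb}
\int\cU(z\lambda^2)\,d\nu\lesssim d+o(1).
\end{equation}

We first show that $\xi$ lives on the scale $1$. Fix $\vs<1/20$ and apply Lemma~\ref{lem:shell}. After scaling, the piece $f_m\xi$ has the parameter $z=4^{-m}A$. There is $m_0$, independent of $N$, such that $\cU(4^{-m}A\lambda^2)\ge1$ for $|m|\ge m_0$ and all $\lambda$ allowed in Lemma~\ref{lem:lower}. By \eqref{lowerb}, $D_A[f_m\xi]\ge c\|f_m\xi\|^2$ for these $m$. Lemma~\ref{lem:shell} then gives
\[
\|f_*\xi\|^2+\sum_{|m|\ge m_0}\|f_m\xi\|^2\to0 .
\]
Let $L_1=2^{m_0}L$, and let $Nn$ be the number of $j\ge3$ with $1/L_1\le|p_j|\le L_1$. We have shown that the part of $\xi$ with $n<1-\vs$ tends to zero.

Take smooth $F_1,F_2\ge0$ with $F_1^2+F_2^2=1$, such that $F_1=0$ below $1-2\vs$ and $F_1=1$ above $1-\vs$. Let $\xi'=F_1(n)\xi\in\cS(2\vs,L_1)$. Then $\|\xi-\xi'\|\to0$. By \eqref{IMS}, $D_A[\xi']\le D_A[\xi]+C/N\to0$. Since $D_A$ is a nonnegative form, also $D_A[\xi-\xi']\to0$. By Lemma~\ref{lem:cut}(e), $\|G_A\xi-G_A\xi'\|\to0$.

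Now apply Lemma~\ref{lem:lower} to $\xi'/\|\xi'\|$ with $z=A$. The resulting $\Psi$ satisfies $\|\Psi\|\simeq1$ and $\|\Psi-G_A\xi\|\to0$. So by \eqref{psiG}, $\|\Psi_N-\Psi/\|\Psi\|\,\|\to0$. By \eqref{lowerb}, $\int\cU(A\lambda^2)\,d\nu\to0$, which means that $\nu$ concentrates at $\lambda=1$. Let $\mu$ be the normalized $y$-marginal of $\nu$. Then \eqref{mixture} gives
\[
\limsup_{N\to\infty}\ \Tr\Big|\gamma^{(k)}_{\Psi_N}-\int|Q_{1,y}^{\otimes k}\ra\la Q_{1,y}^{\otimes k}|\,d\mu(y)\Big|\le8\vs .
\]
Since $\vs$ is arbitrary, this proves (b). \qed

\section{Appendix: Properties of the soliton}

Let $L_-=1-\Delta-a^*Q^2$, $L_+=1-\Delta-3a^*Q^2$ and $\Lambda Q=Q+x\cdot\nabla Q$. We use the following facts from \cite{Kw,W83,W85}.
\begin{enumerate}
\item $Q$ is a Schwartz function with exponential decay.
\item Every optimizing sequence for \eqref{GN} with $\|\psi\|=\|\nabla\psi\|=1$ converges to $Q$ in $H^1$, up to subsequences, translations and phases.
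\item $L_-\ge0$, with kernel spanned by $Q$.
\item The form of $L_+$ is nonnegative on $qL^2$. Its null space there is spanned by $\partial_1Q$, $\partial_2Q$ and $\Lambda Q$.
\end{enumerate}

\begin{lemma}\label{lem:soliton}
\leavevmode
\begin{enumerate}
\item[(a)] On $qL^2$ we have $L_-\ge c(1-\Delta)$ and $L_++4\sum_i|g_i\ra\la g_i|\ge c(1-\Delta)$ as forms.
\item[(b)] For normalized $\psi\in H^1(\R^2)$,
\[
\|\nabla\psi\|^2-\frac{a^*}2\|\psi\|_4^4\ge c\,\|\nabla\psi\|^2\dist(\psi)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Both operators are nonnegative and have essential spectrum $[1,\infty)$. The matrix of scalar products of $g_1,g_2,g_3$ with $\partial_1Q,\partial_2Q,\Lambda Q$ is diagonal, with entries $-\frac12,-\frac12,-R_0^2$. So neither operator has a kernel on $qL^2$, and both are bounded below by a positive constant. Combine this with $L_\pm\ge1-\Delta-C$.

(b) This is a standard stability estimate; see \cite{CFL} for general results of this kind. Suppose it fails along a sequence, scaled so that $\|\nabla\psi\|=1$. Then the sequence is optimizing. Apply the symmetry which moves the nearest $e^{i\theta}Q_{\lambda,y}$ to $Q$. We obtain $\psi=Q+\eta_1+i\eta_2$ with real $\eta_1,\eta_2\to0$ in $H^1$. By the choice of the nearest point, $\eta_2\perp Q$ and $\eta_1\perp\partial_1Q,\partial_2Q,\Lambda Q$. By normalization, $\la Q,\eta_1\ra=O(\|\eta\|^2)$, where $\eta=\eta_1+i\eta_2$. The left side equals
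\[
\la\eta_1,L_+\eta_1\ra+\la\eta_2,L_-\eta_2\ra+O(\|\eta\|_{H^1}^3)\ge c\|\eta\|_{H^1}^2 ,
\]
which is a contradiction.
\end{proof}

\end{document}
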